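\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Lr}{\mathcal L_{\rm ref}}
\newcommand{\RR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Kt}{\widetilde K}
\newcommand{\Ht}{\widetilde H}
\newcommand{\gt}{\widetilde\Gamma}
\newcommand{\dt}{\widetilde\Delta}
\newcommand{\Nv}{\mathbf{N}v}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
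\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{On the Betti Numbers of Congruence Covers in Odd Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of odd dimension $n\ge5$, $n\neq7$. We prove that the total Betti number of an arbitrary congruence cover of $M$ is at least a constant times a positive power of the degree. The corresponding statement is known to be false for $n=3$, and also for non-congruence covers. In higher rank we obtain the same bound for all finite covers of certain compact quotients of ${\rm SO}(a,b)$ with Euler characteristic zero. The proof uses Lefschetz numbers of Hecke correspondences containing reflections.
\end{abstract}

\maketitle

\section{Introduction}

Rademacher conjectured, and Dennin proved in \cite{dennin}, that the modular group has only finitely many congruence subgroups of genus zero; the same holds for any given genus. One can ask the same of any arithmetic hyperbolic manifold: do the Betti numbers of its congruence covers tend to infinity? For closed manifolds of even dimension the answer is yes, by the Gauss--Bonnet formula. In odd dimensions the Euler characteristic and all $L^2$-Betti numbers vanish. As Emery points out in \cite[\S1.2]{emery}, large volume is then no obvious obstacle even to being a rational homology sphere.

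Two negative results are known. In dimension $3$, Calegari and Dunfield constructed in \cite{calegari-dunfield} an infinite tower of congruence covers which are rational homology spheres; Boston and Ellenberg \cite{boston-ellenberg} made this unconditional. These manifolds are of simplest type, that is, they come from a quadratic form. Moreover, by work of Fisher \cite{fisher}, in every odd dimension a closed manifold of simplest type has a finite cover whose fundamental group maps onto $\Z$ with kernel of type ${\rm FP}(\Q)$. The resulting cyclic covers have bounded Betti numbers. A positive answer must therefore use both the dimension and the congruence condition.

In the positive direction, Millson \cite{millson} and Rohlfs--Speh \cite{rohlfs-speh} produced cohomology at sufficiently deep level. Polynomial lower bounds were obtained by Xue \cite{xue}, Cossutta \cite{cossutta}, Kionke--Schwermer \cite{kionke-schwermer} and Kionke \cite{kionke}, among others. These bounds concern principal congruence subgroups and other specially chosen sequences. For arbitrary congruence subgroups, Ab\'ert et al.\ proved a power-saving \emph{upper} bound in \cite{abbgnrs}. We know of no earlier lower bound in odd dimensions which tends to infinity along every sequence of congruence covers.

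In this paper we prove such a bound, with polynomial growth, for all closed manifolds of simplest type in all odd dimensions other than $3$ and $7$. Bounding cohomology from below by the Lefschetz number of an involution is a method of Harder \cite{harder} and Rohlfs \cite{rohlfs}. A general congruence subgroup need not be normalized by any orientation-reversing isometry, so we work with Hecke correspondences, as in the twisted trace formula of Labesse--Schwermer \cite{labesse-schwermer}. The difficulty is that their fixed points contribute with both signs, and we are not allowed to remove the unwanted ones by raising the level.

Section \ref{sec_lef} gives the basic inequality. In Section \ref{sec_refl} we show that the contributions of the reflections need not cancel. In Sections \ref{sec_other} and \ref{sec_local} we use the approximation theorem of Finis and Lapid \cite{finis-lapid} to separate the reflections from all other elliptic elements. The lower bounds are derived in Section \ref{sec_asym}.

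\subsection{Set-up}\label{setup}
Let $F$ be a totally real field with ring of integers $\OO$ and finite adeles $\A_f$. Let $(V,q)$ be an anisotropic quadratic space over $F$, indefinite at some real place, with
$$\dim V=n+1=2m+2,\qquad n\ge5,\quad n\ne7.$$
Put $(x,y)=q(x+y)-q(x)-q(y)$. Let $G$ be the group of similitudes of $q$ modulo scalars, $G^+$ its identity component and $G^-$ its other component. Over an algebraically closed field, $G={\rm O}(V)/\pm1$ and $G^-$ is given by $\det=-1$. For $q(x)\neq0$ we have the \emph{reflection}
$$r_x(y)=y-\frac{(x,y)}{q(x)}\,x .$$
The reflections form a closed subvariety $\RR\subset G^-$.

Fix an arithmetic subgroup $\Gamma\subset G^+(F)$, possibly with torsion. It acts properly and cocompactly on the symmetric space $\mathcal S$ of $G(F\otimes\R)$. When $q$ has signature $(n,1)$ at one real place and is definite at the others, the quotients $\Gamma\backslash\mathcal S$ are exactly the closed orientable arithmetic hyperbolic $n$-orbifolds of simplest type.

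Choose a $\Gamma$-stable $\OO$-lattice $\Lambda$ in the Lie algebra $\g\simeq\bigwedge^2V$. For a finite place $v$, let $K_v$ be the stabilizer of $\Lambda_v$ in $G^+(F_v)$. For a rational prime $p$, put $F_p=F\otimes\Q_p$ and $K_p=\prod_{v|p}K_v$. Let $\pi:{\rm Spin}(q)\to G^+$ be the natural map and let $\Gt=\Res_{F/\Q}{\rm Spin}(q)$. Embed $\Gt$ in some ${\rm GL}_D$ so that the adjoint representation, with its lattice $\Lambda$, is a direct summand. Put
$$\gt=\Gt(\Z),\qquad \Gamma_1=\pi(\gt),\qquad \Kt_p=\Gt(\Z_p),\qquad \Kt=\prod_p\Kt_p .$$
Then $\pi(\Kt_p)\subset K_p$, and $\gt$ is dense in $\Kt$ by strong approximation. We write $\gt(N)$ and $\Kt_p(p^k)$ for principal congruence subgroups. Unless stated otherwise, compact groups carry their Haar probability measure. We often omit $\pi$ from the notation.

For a subgroup $\Delta\subset\Gamma$ of finite index, let $\Ht$ be the closure of $\dt=\gt\cap\pi^{-1}(\Delta)$ in $\Kt$, and put
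$$b(\Delta)=\sum_j\dim H^j(\Delta,\C),\qquad i(\Delta)=[\Kt:\Ht].$$
We call $\Delta$ a \emph{congruence subgroup} of $\Gamma$ if it contains $\Gamma\cap\pi(\gt(N))$ for some $N$. This includes the subgroups defined by congruences in the orthogonal or the adjoint group. Implied constants never depend on $\Delta$.

\subsection{Summary of Results}
Our main result, proved in Section \ref{sec_asym}, is the following.

\begin{theorem}\label{thm_main}
There are $c,\alpha>0$ such that $b(\Delta)\ge c\cdot i(\Delta)^{\alpha}$ for every subgroup $\Delta\subset\Gamma$ of finite index.
\end{theorem}

For congruence subgroups, $i(\Delta)$ is comparable to the index in $\Gamma$. This gives the analogue of Dennin's theorem.

\begin{corollary}\label{cor_hyp}
Let $M$ be a closed orientable arithmetic hyperbolic orbifold of simplest type and of odd dimension $n\ge5$, $n\ne7$. There are $c,\alpha>0$ such that every congruence cover $M'$ of $M$ satisfies
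$$\sum_{j}\dim H^j(M',\Q)\ \ge\ c\cdot\vol(M')^{\alpha}.$$
In particular, only finitely many congruence covers of $M$ have total Betti number below a given bound, and only finitely many are rational homology spheres.
\end{corollary}

In higher rank the congruence condition can be dropped.

\begin{corollary}\label{cor_higher}
Assume that $\dim V\ge10$ and that $\mathcal S$ has rank at least $2$. There are $c,\alpha>0$ such that $b(\Delta)\ge c\,[\Gamma:\Delta]^\alpha$ for every subgroup $\Delta\subset\Gamma$ of finite index.
\end{corollary}

This applies for instance to lattices in ${\rm SO}(a,b)$ with $a,b\ge3$ odd and $a+b\ge10$, where the Euler characteristic is zero.

The constants above depend on $\Gamma$ and are not explicit, and the proof does not tell in which degree the cohomology grows. We do not treat lattices which do not come from quadratic forms. The case $n=7$ also remains open, see Remark \ref{rem_37}.

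\section{A Lefschetz formula for Hecke correspondences}\label{sec_lef}

An element of $G^-(F)$ is \emph{elliptic} if it fixes a point of $\mathcal S$. Such an element is semisimple. For a locally constant, compactly supported function $f$ on $G^-(\A_f)$, put
$$O_\gamma(f)=\int_{\Kt}f(x\gamma x^{-1})\,dx,\qquad
\|f\|=\sum_{g\in\Gamma_1\backslash G^-(F)}\int_{\Kt}|f(xg)|\,dx .$$
The \emph{Lefschetz number} of $f$ is
$$\LL(f)=\sum_{\gamma}\chi(\Gamma_{1,\gamma})\,O_\gamma(f).$$
Here $\gamma$ runs over the $\Gamma_1$-conjugacy classes of elliptic elements of $G^-(F)$, the group $\Gamma_{1,\gamma}$ is the centralizer, and $\chi$ is the virtual Euler characteristic. A compact subset of $G^-(\A_f)$ meets only finitely many cosets $\Gamma_1g$. It also meets only finitely many elliptic classes, by the compactness of the fixed point sets in the proof below.

For a single involution normalizing $\Delta$, the next proposition is the bound of Harder and Rohlfs; see \cite[\S2]{sengun-turkelli} for that bound in terms of centralizers.

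\begin{proposition}\label{prop_lef}
If $f$ is left invariant under $\Delta$, then $|\LL(f)|\le b(\Delta)\,\|f\|$.
\end{proposition}

\begin{proof}
Choose a torsion-free normal subgroup $\Gamma_2$ of finite index in $\Gamma_1$ which lies in $\Delta$ and under which $f$ is bi-invariant. Consider the operator
$$T=\frac1{[\Gamma_1:\Gamma_2]}\sum_{g\in G^-(F)/\Gamma_2}f(g)\,g_*$$
on the harmonic forms of the closed manifold $\Gamma_2\backslash\mathcal S$. Its image consists of $\Delta$-invariant forms, so its rank is at most $b(\Delta)$. Each $g_*$ preserves the mean square norm, and a double coset of $\Gamma_2$ contains equally many left and right cosets. Since $\gt$ is dense in $\Kt$, the norm of $T$ is therefore at most $\|f\|$. Hence the alternating sum of the traces of $T$ has absolute value at most $b(\Delta)\|f\|$.

The fixed point set of the correspondence $\Gamma_2g\Gamma_2$ is the disjoint union of the closed manifolds $\Gamma_{2,\gamma}\backslash\mathcal S^\gamma$, where $\gamma$ runs over the elliptic $\Gamma_2$-classes in $\Gamma_2g\Gamma_2$. The correspondence is locally an isometry, so $\det(1-d\gamma)>0$ on the normal spaces. By the Lefschetz--Hopf formula, each component contributes its Euler characteristic $\chi(\Gamma_{2,\gamma})=[\Gamma_{1,\gamma}:\Gamma_{2,\gamma}]\,\chi(\Gamma_{1,\gamma})$. Collecting the $\Gamma_2$-classes into $\Gamma_1$-classes, we get
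$$\sum_j(-1)^j\tr(T\mid H^j)=\sum_\gamma\frac{\chi(\Gamma_{1,\gamma})}{[\Gamma_1:\Gamma_2]}\sum_{x\in\Gamma_2\backslash\Gamma_1}f(x\gamma x^{-1})=\LL(f).\qedhere$$
\end{proof}

\section{Lefschetz numbers for reflections}\label{sec_refl}

Let $\Lr(f)$ be the part of $\LL(f)$ coming from $\gamma\in\RR(F)$. In hyperbolic space, $r_x$ fixes either a hyperplane or a point, and for $n\equiv3\bmod4$ the two kinds contribute with opposite signs. In this section we find a $\Gamma$-invariant $f$ with $\Lr(f)\ne0$.

Fix an $\OO$-lattice $L\subset V$. At a finite place $v$ we use the normalized absolute value, so that $|\varpi|=\Nv^{-1}$ for a uniformizer $\varpi$, and the norms defined by $L_v$ and $\Lambda_v$. We call $p$, and the places $v$ above it, \emph{good} if $p$ is odd and unramified in $F$, each $L_v$ is self-dual with $\Lambda_v=\bigwedge^2L_v$, and $\Kt_p=\prod_{v|p}{\rm Spin}(L_v)$. Almost all primes are good. At a good place, the elements of $K_v$ are represented by similitudes preserving $L_v$.

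Put $\delta=(-1)^{m+1}\det q$, and let $\varepsilon_v(t)=(t,\delta)_v$ be the Hilbert symbol.

\subsection{Siegel's formula}
Contracting a volume form of $V$ with the Euler vector field and dividing by $q^{m+1}$ gives an $F$-rational form $\omega$ of top degree on $\PP(V)\setminus\{q=0\}$. It is $G$-invariant up to sign. Let $V_t$ be the affine quadric $q=t$, and put
$$I_v(t,f_v)=\int_{V_t(F_v)}f_v(r_x)\,|\omega|_v .$$
This depends only on the square class of $t$ in $F_v^*$. We write $I_v(t,U)$ when $f_v$ is the characteristic function of $U$.

\begin{lemma}\label{lem_siegel}
For $f=\prod_vf_v$ we have
$$\Lr(f)=\sum_{t\in F^*/F^{*2}}I_\infty(t)\prod_{v<\infty}I_v(t,f_v),$$
with finitely many non-zero terms. The number $I_\infty(t)$ depends only on the signs of $t$. It is non-zero exactly when $q$ represents $t$ at all real places, and then its sign is a fixed sign times $\prod_{v|\infty}\varepsilon_v(t)$.
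\end{lemma}

\begin{proof}
The reflections $r_x$ with $q(x)\in tF^{*2}$ correspond to $V_t(F)/\pm1$. Up to a fixed positive factor, they contribute
$$\sum_{x\in\gt\backslash V_t(F)}\chi(\gt_x)\,O_{r_x}(f).$$
By Hasse--Minkowski, $V_t(F)$ is non-empty when $t$ is represented at the real places.

The stabilizer ${\rm Spin}(x^\perp)$ is semisimple and simply connected, and has Tamagawa number $1$ by \cite{weil-adeles}. The Galois cohomology of simply connected groups vanishes at the finite places and satisfies the Hasse principle \cite[Ch.~6]{platonov-rapinchuk}. So ${\rm Spin}(q)(\A_f)$ is transitive on $V_t(\A_f)$, and the rational orbits on $V_t$ correspond to the real ones. Use the Tamagawa measures compatible with $\omega$. Unfolding and strong approximation show that, on each rational orbit, the sum of ${\rm covol}(\gt_x)\,O_{r_x}(f)$ equals $\prod_vI_v(t,f_v)$ divided by the Tamagawa volume of $\Kt$.

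Since $\dim x^\perp$ is odd, $\chi(\gt_x)$ is a non-zero multiple of ${\rm covol}(\gt_x)$, see \cite[\S3]{serre}. The factor depends only on the signs of $t$, because lines with the same signs are conjugate under ${\rm O}(V\otimes\R)$. A real place where $q$ has signature $(a,b)$ contributes the sign $(-1)^{(a-1)b/2}$ if $t>0$, and $(-1)^{a(b-1)/2}$ if $t<0$. The quotient of these is $(-1)^{m+1-b}$, which is the sign of $\delta$.
\end{proof}

\subsection{Non-vanishing}
For $B\ge1$, the set
$$\Omega_v(B)=\{g\in G^-(F_v):\|\Ad g\|\le B\}$$
is compact, open and bi-invariant under $K_v$. On $\bigwedge^2V$ we have $\Ad r_x=1-A(x)/q(x)$, where
$$A(x)(y\wedge z)=(x,y)\,x\wedge z+(x,z)\,y\wedge x$$
is non-zero for $x\neq0$. So $r_x\in\Omega_v(B)$ if and only if $|q(x)|\ge\|A(x)\|/B$. At a good place, $\|\Ad r_x\|=|q(x)|^{-1}$ for primitive $x\in L_v$.

\begin{lemma}\label{lem_weil}
For each finite place $v$ there is $B\geq1$ such that
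$$\sum_{t\in F_v^*/F_v^{*2}}\varepsilon_v(t)\,I_v(t,\Omega_v(B))\ne0.$$
\end{lemma}

\begin{proof}
Put $L'=L_v\setminus\varpi L_v$ and
$$Z(s)=\int_{L'}\varepsilon_v(q(x))\,|q(x)|^s\,dx .$$
Let $Z_j(s)$ be the same integral restricted to $|q(x)|\ge\|A(x)\|\,|\varpi|^{j}$. For $B=\Nv^j$, the sum in question is a positive multiple of $Z_j(-m-1)$.

On $L'$ the map $q$ is a submersion and $\|A(x)\|$ is locally constant. Summing a geometric series, we find that for large $j$
$$Z(s)=Z_j(s)+E(s)\big(\varepsilon_v(\varpi)|\varpi|^{s+1}\big)^j .$$
Here $E(s)$ is independent of $j$, is holomorphic off the line ${\rm Re}\,s=-1$, and is zero if $\varepsilon_v$ is ramified. If $Z_j(-m-1)$ vanished for all large $j$, then $Z(-m-1)$ would vanish. So it suffices to show that
$$\frac{Z(s)}{1-|\varpi|^{2s+2m+2}}=\int_{L_v}\varepsilon_v(q(x))|q(x)|^s\,dx=\int_{F_v}\varepsilon_v(t)|t|^s\,h(t)\,dt$$
has a pole at $s=-m-1$, where $h(t)dt$ is the image under $q$ of the Haar measure of $L_v$.

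By Weil's evaluation of Gauss integrals \cite{weil-unitaires}, the Fourier transform of $h$ equals $c_1\varepsilon_v(y)|y|^{-m-1}$ for large $|y|$, with $c_1\ne0$. The same holds for $h_0(t)=\varepsilon_v(t)|t|^m1_{\OO_v}(t)$, with a local gamma factor $c_2\ne0$ in place of $c_1$. Thus $h-(c_1/c_2)h_0$ is locally constant of compact support, and contributes poles only on ${\rm Re}\,s=-1$. The contribution of $h_0$ is $\int_{\OO_v}|t|^{s+m}dt$, which has the required pole.
\end{proof}

\begin{proposition}\label{prop_nonvan}
There is a compact open set $\Omega=\prod_v\Omega_v\subset G^-(\A_f)$ with $\Lr(1_\Omega)\ne0$, such that each $\Omega_v$ is bi-invariant under $K_v$ and almost all $\Omega_v$ equal $\Omega_v(1)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the real places and the places which are not good. For finite $v\in\Sigma$, choose $\Omega_v$ by Lemma \ref{lem_weil}. On the finite group $\prod_{v\in\Sigma}F_v^*/F_v^{*2}$, put
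$$W(a)=I_\infty(a)\prod_{v\in\Sigma,\ v<\infty}I_v(a_v,\Omega_v),\qquad\varepsilon_\Sigma=\prod_{v\in\Sigma}\varepsilon_v .$$
By Lemmas \ref{lem_siegel} and \ref{lem_weil}, $\sum_a\varepsilon_\Sigma(a)W(a)\ne0$.

Let $E\subset F^*/F^{*2}$ be the finite group of classes with even valuation outside $\Sigma$. Hilbert reciprocity shows that $\varepsilon_\Sigma$ is trivial on $E$. Hence $\sum_a\varepsilon_\Sigma(a)\sum_{u\in E}W(au)\neq0$. By weak approximation, there is $t_0\in F^*$ with $\sum_{u\in E}W(t_0u)\ne0$.

For $v\notin\Sigma$, let $\Omega_v$ be $\Omega_v(1)$ if $\ord_vt_0$ is even, and $\Omega_v(\Nv)\setminus\Omega_v(1)$ otherwise. Then $I_v(t,\Omega_v)=0$ unless $\ord_vt\equiv\ord_vt_0\bmod2$. In that case it is positive and independent of $t$, because every unit is the multiplier of a similitude of $L_v$. By Lemma \ref{lem_siegel}, $\Lr(1_\Omega)$ is a positive multiple of $\sum_{u\in E}W(t_0u)$.
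\end{proof}

We fix this $\Omega$ from now on, and put $\Omega_p=\prod_{v|p}\Omega_v$.

\section{The other elliptic classes}\label{sec_other}

In this section the ground field is algebraically closed of characteristic zero. Let $Q\subset\PP(V)$ be the quadric $q=0$, which has dimension $2m$.

Let $\gamma\in G^-$ be semisimple, and lift it to $\hat\gamma\in{\rm O}(V)$. Both $1$ and $-1$ are eigenvalues of $\hat\gamma$ of odd multiplicity, and the other eigenvalues come in inverse pairs. Therefore
\begin{equation}\label{eq_eigen}
\text{if $\gamma\notin\RR$, every eigenspace of $\hat\gamma$ has dimension at most $n-2$.}
\end{equation}

\begin{lemma}\label{lem_transv}
Let $C,C'$ be $G^+$-conjugacy classes of semisimple elements of $G^-\setminus\RR$.
\begin{enumerate}
\item If $Y\subset Q$ is closed of dimension $s$ with $1\le s\le2m-2$, then $\dim(Y\cap\gamma Y)\le s-2$ for generic $\gamma\in C$. For $s=1$ this means that the intersection is empty.
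\item For generic $(\gamma,\gamma')\in C\times C'$, the set $\{y\in Q:\gamma y=\gamma'y\}$ has codimension at least $4$ in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y,z\in Q$, put $C(y,z)=\{\gamma\in C:\gamma y=z\}$. By \eqref{eq_eigen}, the fixed locus of an element of $C$ has codimension at least $2$ in $Q$. As $G^+$ is transitive on $Q$, the set $C(y,y)$ has codimension at least $2$ in $C$.

The stabilizer of $y$ has three orbits on $Q$: the point $y$, the rest of $Q\cap y^\perp$, of dimension $2m-1$, and an open orbit. The map $C\to Q$, $\gamma\mapsto\gamma y$, is equivariant for this stabilizer. Since $\hat\gamma+\hat\gamma^{-1}$ is not a scalar, the form $(\hat\gamma y,y)$ does not vanish on all of $Q$, so the image meets the open orbit. The preimage of the middle orbit therefore has positive codimension in the irreducible variety $C$. It follows that $C(y,z)$ has codimension at least $2m$ whenever $z\ne y$.

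Hence the set of $(\gamma,y,z)\in C\times Y\times Y$ with $\gamma y=z$ has dimension at most
$$\dim C+\max(2s-2m,\,s-2)=\dim C+s-2 .$$
This gives (1). For each $y$, the pairs with $\gamma y=\gamma'y$ have codimension at least $\min(2m,4)=4$ in $C\times C'$. This gives (2).
\end{proof}

\begin{lemma}\label{lem_subgroups}
Let $X$ be a proper closed subgroup of $G^+$. Then either $X^0$ fixes exactly one point of $\PP(V)$, or $X$ stabilizes a closed subset of $Q$ of dimension $s$ with $1\le s\le2m-2$.
\end{lemma}

\begin{proof}
Taking finite unions of translates, we may assume that $X$ is connected. Suppose that $X$ stabilizes a subspace $W$ with $2\le\dim W\le2m$. Replacing $W$ by $W^\perp$ if necessary, we have $\dim W\ge m+1$, and then $\PP(W)\cap Q$ is as required. If there is no such $W$ but $V$ is reducible, then there is exactly one invariant line.

Suppose now that $V$ is irreducible, so that $X$ is semisimple. Let $y$ be a highest weight vector, of weight $\lambda\neq0$. The orbit $Y$ of its line is closed, has positive dimension and lies in $Q$. We have to exclude the dimensions $2m-1$ and $2m$.

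Assume that $Y$ is a divisor in $Q$. The homogeneous coordinate ring of $Q$ is factorial, so the ideal of $Y$ in it is generated by one form $P$, say of degree $l$. Since $X$ is semisimple, we can take $P$ to be an invariant form on $V$. Irreducibility excludes $l=1$, and Schur's lemma excludes $l=2$. If $l\ge3$, then $dP(y)\in V^*\simeq V$ has weight $(l-1)\lambda$ and so is zero. Thus $dP$ vanishes along $Y$, which is impossible since $Y$ is reduced.

Assume that $Y=Q$. As $Q$ has Picard number one, $X$ is simple. By a theorem of Onishchik and Demazure \cite{demazure}, a simple adjoint group is the full connected automorphism group of each of its non-trivial flag varieties, with three exceptions. In these the variety is a projective space, the quadric of dimension $5$, or a spinor variety. The quadric $Q$ is of this kind only for $m=3$. So $X=G^+$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_geom}
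Let $d\geq 1$ and let $X$ be a proper closed subgroup of $(G^+)^d$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The Zariski closure of $X\cdot\RR^d$ contains no product $C_1\times\dots\times C_d$ of semisimple classes in $G^-\setminus\RR$. In particular, it is not all of $(G^-)^d$.
\item[(b)] Acting through one of the $d$ factors, $X^0$ fixes exactly one point of $\PP(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (b) fails. Suppose first that some projection $X_j$ of $X$ is proper, and take an $X_j$-stable $Y\subset Q$ of dimension $s$ as in Lemma \ref{lem_subgroups}. A reflection fixes a hyperplane pointwise, so $\dim(Y\cap gY)\ge s-1$ for all $g\in X_j\RR$. This is a closed condition on $g$, and by Lemma \ref{lem_transv}(1) it fails somewhere on $C_j$.

Suppose now that all projections are onto. Since $G^+$ is simple, Goursat's lemma shows that the projection of $X$ to some pair of factors, say the first two, is the graph of an automorphism. As $m\ne3$, this automorphism is conjugation by some $a\in G$. For $(g_j)\in X\RR^d$, the elements $ag_1a^{-1}$ and $g_2$ agree on the intersection of two hyperplanes, hence on a subset of $Q$ of codimension at most $2$. The latter is again a closed condition, and by Lemma \ref{lem_transv}(2) it fails somewhere on $C_1\times C_2$.
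\end{proof}

\begin{remark}\label{rem_37}
Proposition \ref{prop_geom} is false in the two excluded dimensions. For $n=3$ take for $X$ one simple factor of $G^+$, and for $n=7$ take the image of ${\rm Spin}_7$ in its spin representation. In both cases $X$ fixes no line and $X\RR$ is dense in $G^-$.
\end{remark}

\section{Local test functions}\label{sec_local}

On $\PP(V_v)$ we have the ultrametric $\|x\wedge y\|/(\|x\|\,\|y\|)$. Let $d_v$ be the maximum of its translates under $K_v$. This is a $K_v$-invariant ultrametric with values in $|F_v|$. It is comparable to the first one, and equal to it at good places.

\subsection{Volume estimates}
The first estimate is of a standard kind; compare the appendix of \cite{finis-lapid}.

\begin{lemma}\label{lem_sublevel}
Let $\phi_1,\dots,\phi_s$ be integral polynomials in the matrix entries which are linearly independent on $\Gt$. There is $\theta>0$ such that, uniformly in the prime $p$, in $0\neq a\in\Z_p^s$ and in $y>0$,
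$$\vol\Big\{x\in\Kt_p:\ \ord_p\sum_ja_j\phi_j(x)\ge y+\min_j\ord_pa_j\Big\}\ll p^{-\theta y}.$$
\end{lemma}

\begin{proof}
If $x_1,\dots,x_s$ lie in this set, then $\Phi=\det(\phi_j(x_i))$ has valuation at least $y$. So it suffices to prove such a bound for the single non-zero function $\Phi$ on $\Gt^s$.

Cover $\Gt^s$ by finitely many affine open sets with \'etale coordinates $z=(z_1,\dots,z_r)$. On each of them $\Phi$ is algebraic over $\Q(z)$, and hence divides a non-zero polynomial $P(z)$. For almost all $p$ these data have good reduction. Then $\Kt_p^s$ consists of $\asymp p^r$ residue discs, and the charts map them isometrically, with bounded multiplicity, onto residue discs of $\Z_p^r$. For each remaining $p$, the same comparison of measures holds up to constants by compactness. We are reduced to the bound $\vol\{z\in\Z_p^r:\ord_pP(z)\ge y\}\ll p^{-\theta'y}$. This follows for $r=1$ by factoring $P$, and in general by induction on $r$.
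\end{proof}

\begin{lemma}\label{lem_lines}
Fix a semisimple $\gamma\in G^-(F)\setminus\RR(F)$. Uniformly in $p$, in $v|p$, in $e,e'\in\PP(V_v)$ and in $0<\rho\le1$, we have
\begin{align*}
\vol\{x\in\Kt_p:d_v(xe',e)\le\rho\}&\ll\rho^2,\\
\vol\{x\in\Kt_p:d_v(x\gamma x^{-1}e,e)\le\rho\}&\ll\rho^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $y\in L_v$ be primitive. We claim that the image of Haar measure under $x\mapsto xy$ gives mass $O(\rho^n)$ to each ball of radius $\rho$ in $V_v$. At a good place, $\Kt_p$ is transitive on the primitive vectors of length $q(y)$, and these form a smooth hypersurface with $\gg\Nv^n$ points modulo $\varpi$. At each of the other places, the claim follows by compactness, because the orbit maps have rank $n$.

The vectors of norm $\asymp1$ within $O(\rho)$ of a subspace of dimension $j$ are covered by $O(\rho^{-j})$ such balls. The case $j=1$ gives the first estimate.

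For the second, note that $d_v(x\gamma x^{-1}e,e)=d_v(\gamma x^{-1}e,x^{-1}e)$. Let $\hat\gamma$ be a similitude over $F$ representing $\gamma$. If $\|y\|\asymp1$ and $d_v(\gamma y,y)\le\rho$, then $\hat\gamma y=\lambda y+O(\rho)$ for some $\lambda\in F_v$. As $\hat\gamma$ is semisimple, for small $\rho$ the vector $y$ is within $O(\rho)$ of an eigenspace of $\hat\gamma$ in $V_v$. At almost all $v$, the eigenvalues are integral and distinct modulo $v$ and the eigenprojections are integral, so this holds for all $\rho<1$ with constant $1$. By \eqref{eq_eigen} we may take $j\le n-2$.
\end{proof}

By contrast, the reflections which almost fix a given line have measure of order $\rho$. We need two versions of this fact, one for large primes and one for a fixed prime.

\begin{lemma}\label{lem_good}
Let $v$ be good, $e\in\PP(V_v)$ and $\rho=|\varpi|^l$ with $l\ge1$. Put $U=\{g\in\Omega_v(1):d_v(ge,e)\le\rho\}$. Then for all $t$
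$$I_v(t,U)=\rho\,\big(1+O(\Nv^{-2})\big)\,I_v(t,\Omega_v(1)),$$
where the implied constant depends only on $n$.
\end{lemma}

\begin{proof}
We may assume that $t$ is a unit and that $e$ is a primitive vector. For $x\in V_t(\OO_v)$, we have $r_x\in U$ if and only if $(x,e)\,x\wedge e\equiv0\bmod\varpi^l$. As $t$ is a unit, the two factors cannot both vanish modulo $\varpi$.

The condition $x\wedge e\equiv0\bmod\varpi^l$ has relative measure $O(\rho^n)$. Modulo $\varpi$, the quadric $V_t$ has $\Nv^{2m+1}(1+O(\Nv^{-m}))$ points, and its section by $(x,e)=0$ is transverse with $\Nv^{2m}(1+O(\Nv^{-m}))$ points. By Hensel's lemma, the condition $(x,e)\equiv0\bmod\varpi^l$ has relative measure $\rho(1+O(\Nv^{-m}))$.
\end{proof}

\begin{lemma}\label{lem_fixed}
Fix a finite place $v$ and a class $\tau\in F_v^*/F_v^{*2}$. There is $B\ge1$ with the following property. For every $e\in\PP(V_v)$ and all sufficiently small $\rho$, there is $e'$ with $d_v(e,e')\ll\rho$ such that $U=\{g\in\Omega_v(B):d_v(ge',e)\le\rho\}$ satisfies
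$$I_v(\tau,U)\gg\rho,\qquad I_v(t,U)\ll\rho^2\quad\text{for }t\notin\tau .$$
All bounds are uniform in $e$.
\end{lemma}

\begin{proof}
Represent $e$ by a vector of norm $1$. The hyperplane $e^\perp$ contains a non-degenerate subspace of dimension $4$, so it represents $\tau$. By compactness of $\PP(V_v)$, there is a compact subset of $q^{-1}(\tau)$ which meets every $e^\perp$. Choose $B$ so that $r_x\in\Omega_v(B)$ for $x$ in a neighborhood of this subset. Elements of $\Omega_v(B)$ are uniformly bi-Lipschitz, so $d_v(r_xe',e)\asymp d_v(r_xe,e')$ for $r_x\in\Omega_v(B)$.

Let $M$ be a large constant to be fixed later, and let $\rho$ be small in terms of $M$. Until $M$ is fixed, implied constants are independent of it. Take $x_1\in e^\perp$ in our compact set, and take $w$ with $(w,e)=1$ and $\|w\|\ll1$. Choose $s\in F_v$ with $|s|\asymp M\rho$, and put
$$x_0=x_1+sw,\qquad a_0=s/q(x_0),\qquad e'=r_{x_0}e=e-a_0x_0 .$$
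Then $q(x_0)\in\tau$, $|q(x_0)|\asymp1$ and $|a_0|\asymp M\rho$. Also $\|e\wedge x_0\|\asymp1$, since $(x_0,e)$ is small and $(x_0,x_0)$ is not.

Consider $x=x_0+u+s'w$ with $u\in e^\perp$, $\|u\|\le c_0/M$ and $|s'|\le c_0\rho$. Then $r_xe=e'+O(c_0\rho)$. For a small constant $c_0$ we get $r_x\in U$ and $q(x)\in\tau$. Hence $I_v(\tau,U)\gg M^{-n}\rho$.

Conversely, let $r_x\in U$ with $\|x\|=1$, so that $|q(x)|\asymp1$. The lines with $\|e\wedge x\|\le\rho^{1/2}$ have measure $O(\rho^{n/2})=O(\rho^2)$. It remains to show that all the others have $q(x)\in\tau$. Put $a=(x,e)/q(x)$. Then
$$r_xe\wedge e'=e\wedge(ax-a_0x_0)+aa_0\,x\wedge x_0=O(\rho).$$
This gives $|a|\,\|e\wedge x\|\ll M\rho$, so $|a|\ll M\rho^{1/2}$ and $aa_0=O(\rho)$. Therefore
\begin{equation}\label{eq_ax}
ax-\lambda e=a_0x_0+O(\rho)
\end{equation}
for some $\lambda\in F_v$. For large $M$, wedging \eqref{eq_ax} with $e$ gives $|a|\gg|a_0|\asymp M\rho$, and hence $|\lambda|\ll|a|$. Pairing \eqref{eq_ax} with $e$ gives $|\lambda q(e)|\ll|a|^2+\rho$. Now
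$$q(ax-\lambda e)=a^2q(x)(1-\lambda)+\lambda^2q(e),$$
so applying $q$ to \eqref{eq_ax} yields
$$a^2q(x)\big(1+O(|a|+M^{-1})\big)=a_0^2q(x_0)\big(1+O(M^{-1})\big).$$
For $M$ large and $\rho$ small, both factors in parentheses are squares. Thus $q(x)\in\tau$.
\end{proof}

\subsection{A dichotomy for subgroups of large level}
The \emph{level} of an open subgroup of $\Kt_p$ is the least $p^k$, $k\ge0$, such that it contains $\Kt_p(p^k)$. The following approximation theorem holds for every simply connected semisimple group over $\Q$.

\begin{theorem}[Finis--Lapid, {\cite[\S3]{finis-lapid}}]\label{thm_fl}
There are $J\ge1$ and $\epsilon>0$, independent of $p$, with the following property. Every open subgroup of $\Kt_p$ of level $p^k>1$ has an open subgroup of index at most $J$ contained in $(X(\Q_p)\cap\Kt_p)\,\Kt_p(p^{\lceil\epsilon k\rceil})$, for some proper connected algebraic subgroup $X$ of $\Gt$ defined over $\Q_p$.
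\end{theorem}

Given $\Delta$, let $\Ht_p$ be the projection of $\Ht$ to $\Kt_p$, and let $p^{k_p}$ be its level. Let $H_p$ be the closure of $\Delta$ in $K_p$. It is open, and contains $\pi(\Ht_p)$ with index at most $[\Gamma:\Gamma\cap\Gamma_1]$.

Let $\mathcal E$ be a set of representatives for the $\Gamma_1$-classes of elliptic elements of $G^-(F)\cap\Omega$ which are not reflections. Let $\mathcal F$ be a set of representatives for $\Gamma_1\backslash(G^-(F)\cap\Omega)$. Both sets are finite and independent of $\Delta$.

\begin{proposition}\label{prop_dich}
There are $\eta>0$ and $N_0>1$ such that, for all $\Delta$ and $p$ with $p^{k_p}\ge N_0$, one of the following holds.
\begin{enumerate}
\item[(I)] The compact open set $U_p=H_p\cdot(\RR(F_p)\cap\Omega_p)$ satisfies
$$\vol\{x\in\Kt_p:x\gamma x^{-1}\in U_p\}\le p^{-\eta k_p},\qquad\vol\{x\in\Kt_p:xg\in U_p\}\le p^{-\eta k_p}$$
for all $\gamma\in\mathcal E$ and $g\in\mathcal F$.
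\item[(II)] There are $v|p$ and $e\in\PP(V_v)$ with $d_v(he,e)\le p^{-\eta k_p}$ for all $h\in H_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose not. Then for each $i\geq2$ there is a counterexample $(p_i,k_i,\Ht_i,H_i,U_i)$ with $p_i^{k_i}\ge i$ and $\eta=1/i$. Fix a non-principal ultrafilter on the indices. Limits are taken along it, and ``most $i$'' means all $i$ in some member of it. Put
$$\mathcal Z=\prod_i\Z_{p_i},\qquad\p=\Big\{(a_i)\in\mathcal Z:\ \lim\frac{\ord_{p_i}a_i}{k_i}>0\Big\}.$$
Then $\p$ is a prime ideal, and $\p\cap\Z=0$ because $p_i^{k_i}\to\infty$. So the fraction field $\kappa$ of $\mathcal Z/\p$ has characteristic zero.

Let $\mathbf G^\pm$ and $\mathbf R$ be the restrictions of scalars of $G^\pm$ and $\RR$ to $\Q$. We view them, through $\Ad$ and a basis of $\Lambda$, as closed subvarieties of a matrix space. A sequence of $\Q_{p_i}$-points whose denominators divide a fixed integer has a \emph{reduction}, which is a $\kappa$-point. This applies to all sequences in the $K_{p_i}$ or in the $\Omega_{p_i}$. Let $X\subset\mathbf G^+_\kappa$ be the Zariski closure of the reduction of $\prod_iH_i$.

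We first show that $X$ is proper. Let $\mathcal A\subset{\rm End}_\Q(\g)$ be the span of $\Ad\Gt$, and let $r=\dim\mathcal A$. The adjoint image of a proper connected subgroup of $\Gt$ cannot span $\mathcal A$. Otherwise its Lie algebra would be an ideal, and the subgroup would act trivially on the complementary ideal, on which $\mathcal A$ does not act by scalars.

By Theorem \ref{thm_fl}, each $H_i$ therefore has a subgroup $H_i'$ of bounded index such that, for any $r$ elements of $H'_i$, all $r\times r$ minors formed from their matrix entries are divisible by $p_i^{\lceil\epsilon k_i\rceil}$. So the reduction of $\prod_iH_i'$ does not span $\mathcal A\otimes\kappa$. It has finite index in the reduction of $\prod_iH_i$, because reduction factors through the ultraproduct. Hence $X$ is proper.

Over $\bar\kappa$ we have $\mathbf G^+=(G^+)^d$ with $d=[F:\Q]$, and we apply Proposition \ref{prop_geom}.

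Assume that case (a) holds. Let $Z$ be the closure of $X\mathbf R$, which is defined over $\kappa$, and let $\gamma\in\mathcal E$. There is a polynomial $P=(P_i)$ over $\mathcal Z$ whose reduction vanishes on $Z$ but not on the conjugacy class of $\gamma$. Every sequence $u_i\in U_i$ reduces into $Z$. Choosing $u_i$ to minimize $\ord P_i(u_i)$, we find $c_0>0$ such that $\ord P_i\ge c_0k_i$ on all of $U_i$, for most $i$.

After multiplying $P$ by an integer, write $P(x\gamma x^{-1})=\sum_ja_j\phi_j(x)$ on $\Gt$, with $a_j\in\mathcal Z$ and with $\phi_j$ as in Lemma \ref{lem_sublevel}. Some $a_j$ is not in $\p$, so its $i$-th component has valuation at most $c_0k_i/2$ for most $i$. By Lemma \ref{lem_sublevel}, the first volume in (I) is $\ll p_i^{-\theta c_0k_i/2}$. This is less than $p_i^{-k_i/i}$ for most $i$. The same argument applies to $x\mapsto xg$, whose image is all of $\mathbf G^-$. So (I) holds for most $i$, a contradiction.

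Assume that case (b) holds, for the factor given by an embedding $\iota:F\to\bar\kappa$. Being unique, the fixed point $e$ of $X^0$ is fixed by $X$ and is defined over $\kappa'=\iota(F)\kappa$. Numbering the places above each $p_i$ writes $\OO\otimes\mathcal Z$ as a product of at most $d$ rings. The map $\OO\otimes\mathcal Z\to\kappa'$ factors through one of them, say $\mathcal Z'=\prod_i\OO_{v_i}$, the product being over most $i$. The image of $\mathcal Z'$ has fraction field $\kappa'$. If $(a_i)$ lies in the kernel $\p'$ of $\mathcal Z'\to\kappa'$, then the sequence of norms lies in $\p$. So $|a_i|\le p_i^{-c_0k_i}$ for some $c_0>0$ and most $i$.

Represent $e$ by a sequence of vectors $e_i\in L_{v_i}$, which we may take to be primitive. Choose $h_i\in H_i$ to maximize $d_{v_i}(h_ie_i,e_i)$. Represent $h_i$ at $v_i$ by a similitude $\hat h_i$ such that the denominators of $\hat h_i^{\pm1}$ divide a fixed integer. The reduction of $(h_i)$ fixes $e$, so after clearing that denominator the coordinates of $(\hat h_ie_i\wedge e_i)$ lie in $\p'$. Thus (II) holds for most $i$, again a contradiction.
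\end{proof}

\section{Asymptotic lower bounds}\label{sec_asym}

Put $N=\prod_pp^{k_p}$. Although $\Ht$ need not be the product of its projections, its index is controlled by $N$.

\begin{lemma}\label{lem_index}
We have $i(\Delta)\ll N^{2D^2}$.
\end{lemma}

\begin{proof}
Choose $p_1\ge D$ such that every $p>p_1$ is good and no proper open subgroup of $\Kt_p$ maps onto $\Gt(\mathbb F_p)$, see \cite[Window 9, Lemma 5]{lubotzky-segal}. Let $T$ be the set of primes with $p\le p_1$ or $k_p\ge1$.

Let $p\notin T$ and let $P$ be a Sylow pro-$p$ subgroup of $\Ht$. It maps onto a Sylow subgroup of $\Ht_p=\Kt_p$. For $\ell\ne p$, its image in ${\rm GL}_D(\Z_\ell)$ is a finite $p$-group, and is abelian because $p>D$. So $[P,P]$ lies in $\Ht\cap\Kt_p$. The latter group is open and normal in $\Kt_p$, and has non-central image in each quasi-simple factor of $\Gt(\mathbb F_p)$. It is therefore all of $\Kt_p$.

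Thus $i(\Delta)$ is the index of the projection of $\Ht$ in $\prod_{p\in T}\Kt_p$. For every prime $\ell$, this index is $[\Kt_\ell:\Ht_\ell]$ times the index of an open subgroup of $\prod_{p\in T,\,p\ne\ell}\Kt_p$. Comparing $\ell$-parts, and using that $\Kt_p(p)$ is a pro-$p$ group, we see that $i(\Delta)$ divides
$$\prod_{p\in T}[\Kt_p:\Ht_p]\,[\Kt_p:\Kt_p(p)].$$
This product is at most $\prod_{p\in T}p^{D^2(k_p+1)}\ll N^{2D^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Proposition \ref{prop_lef} and the fact that $b(\Delta)\ge1$, every left $\Delta$-invariant $f$ supported in a fixed compact set satisfies
\begin{equation}\label{eq_master}
|\Lr(f)|\ll b(\Delta)\Big(\|f\|+\sum_\gamma|O_\gamma(f)|\Big).
\end{equation}
Here $\gamma$ runs over a fixed finite set of semisimple elements which are not reflections. If the support lies in $\Omega$, this set is $\mathcal E$, and $\|f\|$ is a sum over $\mathcal F$.

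Let $p_0\ge N_0$ be a large constant, independent of $\Delta$, such that all places above primes $p>p_0$ are good and have $\Omega_v=\Omega_v(1)$. We treat the primes $p>p_0$ together, and then the others one at a time.

\emph{Large primes.} Put $N'=\prod_{p>p_0}p^{k_p}$, and apply Proposition \ref{prop_dich} to each $p|N'$. If (I) holds, take $U_p$ as there and put $\rho_p=1$. Otherwise take $v$ and $e$ as in (II), let $\rho_p$ be the largest element of $|F_v^*|$ not exceeding $p^{-\eta k_p}$, and put
$$U_p=\{g\in\Omega_p:d_v(g_ve,e)\le\rho_p\}.$$
In both cases $H_pU_p=U_p$; in the second, this is because $d_v$ is an invariant ultrametric. So the characteristic function $f$ of $\prod_{p|N'}U_p\times\prod_{p\nmid N'}\Omega_p$ is left $\Delta$-invariant. Put $\rho=\prod_{p|N'}\rho_p$.

In case (I), $U_p$ and $\Omega_p$ contain the same elements of $\RR(F_p)$, so these primes do not affect $\Lr$. At the other primes we apply Lemma \ref{lem_good} to each of the finitely many terms in Lemma \ref{lem_siegel}. Since $\sum_{p>p_0}p^{-2}\ll p_0^{-1}$, we obtain
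$$\Lr(f)=\rho\,\big(\Lr(1_\Omega)+O(p_0^{-1})\big).$$
By Proposition \ref{prop_nonvan}, $|\Lr(f)|\gg\rho$ once $p_0$ is large.

Each integral on the right hand side of \eqref{eq_master} is a product of local volumes, all at most $1$. By (I) or by Lemma \ref{lem_lines}, the volume at $p|N'$ is $\ll\rho_pp^{-\eta k_p}$. For large $p_0$ it is thus at most $\rho_pp^{-\eta k_p/2}$. Now \eqref{eq_master} reads $\rho\ll b(\Delta)\,\rho\,N'^{-\eta/2}$, that is,
\begin{equation}\label{eq_large}
b(\Delta)\gg N'^{\,\eta/2}.
\end{equation}

\emph{Small primes.} Fix $p\le p_0$ and put $\rho=p^{-\eta k_p}$. We claim that
\begin{equation}\label{eq_small}
b(\Delta)\gg\rho^{-1}=p^{\eta k_p}.
\end{equation}
We may assume that $k_p$ is large. If (I) holds, replace $\Omega_p$ by $U_p$ and leave the other factors of $\Omega$ unchanged. Then $\Lr(f)=\Lr(1_\Omega)\neq0$, and \eqref{eq_master} gives the claim.

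Suppose that (II) holds at the place $v$. For $\tau\in F_v^*/F_v^{*2}$, put
$$c_\tau=\sum_{t\in F^*/F^{*2},\ t\in\tau}I_\infty(t)\prod_{w\ne v}I_w(t,\Omega_w),$$
which is a finite sum. Since $\sum_\tau c_\tau I_v(\tau,\Omega_v)=\Lr(1_\Omega)\ne0$, we can fix $\tau$ with $c_\tau\ne0$. Take $e'$ and $U\subset\Omega_v(B)$ as in Lemma \ref{lem_fixed}, and let $f$ be the characteristic function of $U\times\prod_{w\ne v}\Omega_w$. It is left $\Delta$-invariant, and its support lies in a compact set depending only on $v$. By Lemmas \ref{lem_siegel} and \ref{lem_fixed},
$$|\Lr(f)|=|c_\tau I_v(\tau,U)+O(\rho^2)|\gg\rho .$$
For $g\in U$ we have $d_v(ge',e)\le\rho$ and $d_v(ge',e')\ll\rho$. So Lemma \ref{lem_lines} shows that the right hand side of \eqref{eq_master} is $\ll b(\Delta)\rho^2$. This proves \eqref{eq_small}.

Multiplying \eqref{eq_large} by the inequalities \eqref{eq_small} for all $p\le p_0$, we get $b(\Delta)^{p_0+1}\gg N^{\eta/2}$. The theorem now follows from Lemma \ref{lem_index}.
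\end{proof}

\subsection{Lower bounds in terms of the degree}
Put $\gt_0=\gt\cap\pi^{-1}(\Gamma)$. For every $\Delta$ we have
$$[\gt_0:\dt]=[\Gamma\cap\Gamma_1:\Delta\cap\Gamma_1]\gg[\Gamma:\Delta].$$
It remains to compare this index with $i(\Delta)$.

\begin{proof}[Proof of Corollary \ref{cor_hyp}]
Write $M=\Gamma\backslash\mathcal S$ and $M'=\Delta\backslash\mathcal S$. As $\Delta$ is a congruence subgroup, $\dt$ contains $\gt_0\cap\gt(l)$ for some $l$. Hence
$$i(\Delta)\ge[\gt:\dt\,\gt(l)]\ge[\gt_0:\dt]\gg[\Gamma:\Delta],$$
and Theorem \ref{thm_main} gives the inequality. The finiteness statements follow because $\Gamma$ is finitely generated, and so has finitely many subgroups of each index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_higher}]
Kneser proved in \cite{kneser} that the congruence kernel of ${\rm Spin}(q)$ is finite if $\dim V\ge8$ and the Witt indices at the infinite places add up to at least $2$. The quotient $[\gt:\dt]/i(\Delta)$ is at most the order of this kernel. So $i(\Delta)\gg[\Gamma:\Delta]$ for all $\Delta$, and Theorem \ref{thm_main} applies.
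\end{proof}

\end{document}
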